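\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Wreath products, stable processes and\\ Hilbert space compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the (equivariant) Hilbert space compression of $H\wr G$ from those of $H$ and $G$, for every
non-trivial group $H$ and every infinite, finitely generated group $G$. Unless $G$ is virtually cyclic, it is
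the minimum of $1/2$ and the compressions of the two factors. We obtain the analogous formula in $L^p$ for
$1\le p\le 2$, and show that no formula of this generality exists for $p>2$. As an application,
$\Z\wr(\Z\wr\Z)$ and the non-abelian free solvable groups have Hilbert space compression $1/2$ and
$L^1$-compression $1$.
\end{abstract}

%---------------------------------------------------------------------------
\section*{Introduction}

Let $K$ be a group, with the word metric $d$ of a generating set which may be infinite, and let $p\ge 1$.
Following Guentner and Kaminker \cite{GK}, the \emph{$L^p$-compression} $R^p(K)$ is the supremum of the
$\alpha\in[0,1]$ for which there are a Lipschitz map $f$ from $K$ to a real $L^p$-space (over any measure
space) and a constant $c>0$ such that
\[
\|f(x)-f(y)\|\ge c\cdot d(x,y)^\alpha\qquad\text{whenever } x\ne y\ .
\]
Asking $f$ to be equivariant for some action of $K$ by affine isometries gives the \emph{equivariant
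$L^p$-compression} $R^p_K(K)$. For $p=2$ these are the \emph{Hilbert space compressions} $R(K)$ and $R_K(K)$.

Throughout the paper, $H$ is a non-trivial group with an arbitrary generating set $S$, and $G$ is an infinite
group with a finite generating set $T$. The wreath product $\Gamma=H\wr G=(\bigoplus_G H)\rtimes G$ is
generated by $S\cup T$. We call $H$ \emph{bounded} if its word metric is bounded; for finite $S$, this means
that $H$ is finite.

Stalder and Valette \cite{SV} proved that $R(H\wr\Z)\ge R(H)/(R(H)+1)$, together with an equivariant
counterpart. Our first result replaces these estimates by equalities, and $\Z$ by any $G$.

\begin{Thm}\label{Hilb}
The Hilbert space compressions of $\Gamma=H\wr G$ are as follows.
\begin{enumerate}
\item If $G$ is not virtually cyclic, then
\[
R(\Gamma)=\min\Big\{R(H),R(G),\frac12\Big\}\ ,\qquad
R_\Gamma(\Gamma)=\min\Big\{R_H(H),R_G(G),\frac12\Big\}\ .
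\]
\item If $G$ is virtually cyclic and $H$ is unbounded, then
\[
R(\Gamma)=\min\Big\{R(H),\frac{2R(H)}{2R(H)+1}\Big\}\ ,\qquad
R_\Gamma(\Gamma)=\min\Big\{R_H(H),\frac{2R_H(H)}{2R_H(H)+1}\Big\}\ .
\]
\item If $G$ is virtually cyclic and $H$ is bounded, then $R(\Gamma)=R_\Gamma(\Gamma)=1$.
\end{enumerate}
\end{Thm}

This is the case $p=2$ of the next statement. We write $R^p_\bullet(K)$ for either $R^p(K)$ or $R^p_K(K)$,
the same choice being made for all the groups in a formula. For $t\in[0,1]$, we set
\[
\theta_p(t)=t\quad\text{if } t\le \frac1p\ ,\qquad\quad
\theta_p(t)=\frac{t}{t+1-1/p}\quad\text{if } t\ge\frac1p\ .
\]

\begin{Thm}\label{Lp}
For $1\le p\le 2$, one has
\[
R^p_\bullet(H\wr G)=
\begin{cases}
\min\{R^p_\bullet(H),\,R^p_\bullet(G),\,1/p\} & \text{if $G$ is not virtually cyclic;}\\
\theta_p(R^p_\bullet(H)) & \text{if $G$ is virtually cyclic, $H$ unbounded;}\\
1 & \text{if $G$ is virtually cyclic, $H$ bounded.}
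\end{cases}
\]
\end{Thm}

Let us say which parts were known, for finitely generated $H$. When $G=\Z$, the lower bound is due to Naor
and Peres \cite{NP08}, and Austin, Naor and Peres \cite{ANP} showed that it is sharp for $R(\Z\wr\Z)$.
Brieussel and Zheng \cite{BZ} then proved the formula for the equivariant compression of $H\wr\Z$; this gives
the non-equivariant one if $H$ is amenable. Base groups of polynomial growth were treated in \cite{NP11}, and
free base groups in \cite{CSV}. The upper bound $1/p$ goes back to \cite{AGS,NP08,NP11}. For a general base
group, the best lower bound we know of is that of Li \cite{Li} (see also \cite{Gen}):
\[
R^p(H\wr G)\ge\max\Big\{\frac1p,\frac12\Big\}\cdot\min\Big\{R^1(H),\frac{R^1(G)}{1+R^1(G)}\Big\}\ .
\]
For $p=2$, it never exceeds $1/4$. The main new point in Theorem \ref{Lp} is thus the sharp lower bound for
an arbitrary $G$. The second one is the non-equivariant upper bound for $H\wr\Z$ without amenability.

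Define $W_1=\Z$ and $W_{k+1}=\Z\wr W_k$, and let $S_{r,d}$ be the free solvable group of rank $r$ and derived
length $d$.

\begin{Cor}\label{Ex}
Let $K$ be one of the groups $W_k$ with $k\ge3$, or $S_{r,d}$ with $r,d\ge2$. Then
$R^p_\bullet(K)=\max\{1/p,1/2\}$ for every $p\ge1$.
\end{Cor}

Li proved $R^1(W_k)\ge1/(k-1)$ and asked whether $\inf_k R^1(W_k)>0$ \cite{Li}. Sale proved
$R(S_{r,d})\ge 1/(2d-2)$ and asked whether $R(S_{r,d})$ is ever less than $1/2$ \cite{Sale}. The corollary
answers both questions.

Our last result shows that Theorem \ref{Lp} cannot be extended beyond $p=2$.

\begin{Thm}\label{Big}
Let $p>2$.
\begin{enumerate}
\item One has $R^p_\bullet(\Gamma)\ge R^2_\bullet(\Gamma)$, with equality as soon as
$R^p_\bullet(H)=R^2_\bullet(H)$ and $R^p_\bullet(G)=R^2_\bullet(G)$.
\item Let $H$ be the additive group of $\ell^p$, generated by its closed unit ball, and let $F_2$ be the
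free group of rank two. Then $R^p_\bullet(H)=R^p_\bullet(\Z)=1$, but
\[
R^p_\bullet(H\wr F_2)\le\frac1{2+(1-2/p)^2}<\frac12=R^p_\bullet(\Z\wr F_2)\ .
\]
\end{enumerate}
\end{Thm}

So, for $p>2$, the $L^p$-compression of a wreath product is not a function of those of its factors. Our
example has an infinite generating set, and we do not know a finitely generated one.

As in \cite{CSV,NP11,Li}, our embeddings record the state of the lamps on subsets of $G$ which avoid the
lamplighter. Half-spaces, which are used in \cite{CSV,Li}, are too large to count distant lamps separately.
We use instead small random subsets, built from stable processes. This idea comes from locality-sensitive
hashing \cite{IM,DIIM}: separating $N$ distant points at once costs only a power of $\log N$, which
compression does not see. The upper bounds come from a martingale which follows the lamplighter along a path.

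%---------------------------------------------------------------------------
\section{Preliminaries: wreath products and tours}\label{Prel}

Put $\Lambda=\bigoplus_G H$. The group $G$ acts on $\Lambda$ by $(g\cdot\lambda)_z=\lambda_{g^{-1}z}$, and
the law of $\Gamma$ is $(\eta,g)(\lambda,x)=(\eta\,(g\cdot\lambda),gx)$. We identify $H$ with the summand of
index $1_G$. Right multiplication by $t\in T$ changes $(\lambda,x)$ into $(\lambda,xt)$, and right
multiplication by $h\in H$ replaces $\lambda_x$ by $\lambda_xh$. This gives the usual formula for the word
metric \cite{Par}. For $\gamma=(\lambda,x)$ and $\gamma'=(\mu,y)$, set
\[
A=\{z\in G:\lambda_z\ne\mu_z\}\ ,\qquad J=\sum_{z\in A}d(\lambda_z,\mu_z)\ ,
\]
and let $L$ be the least length of a path from $x$ to $y$ in the Cayley graph of $G$ which visits every point
of $A$. Then
\begin{equation}\label{Dist}
D:=d(\gamma,\gamma')=L+J\ .
\end{equation}
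We keep the notations $A,J,L,D$ in what follows. By (\ref{Dist}), the subgroups $H$ and $G$ are isometrically
embedded in $\Gamma$, so that
\begin{equation}\label{Triv}
R^p_\bullet(\Gamma)\le\min\{R^p_\bullet(H),R^p_\bullet(G)\}\ .
\end{equation}

Say that points are \emph{$r$-separated} if their mutual distances are at least $r$. The following standard
estimate shows that, up to a logarithm, $L$ is seen at a single scale.

\begin{Lem}\label{Tour}
Suppose that $A\not\subset\{x\}$. There are $N,r\ge1$ and $z_1,\dots,z_N\in A$ such that $x,z_1,\dots,z_N$
are $r$-separated and
\[
L\le d(x,y)+2Nr\,(1+\log D)\ .
\]
\end{Lem}

\begin{proof}
Put $z_0=x$. Enumerate $A\setminus\{x\}$ as $z_1,\dots,z_m$, choosing each $z_i$ so that
$r_i=d(z_i,\{z_0,\dots,z_{i-1}\})$ is as large as possible. Then $r_1\ge\dots\ge r_m\ge1$, so that
$z_0,\dots,z_i$ are $r_i$-separated. Joining each $z_i$ to a nearest predecessor gives a tree of length
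$\sum r_i$. Going around this tree and then to $y$, we get $L\le d(x,y)+2\sum r_i$. Choose $N$ maximizing
$Nr_N$, and put $r=r_N$. Then $\sum r_i\le Nr\sum_{i\le m}1/i$, and $m\le D$.
\end{proof}

We shall use the following facts. The class of $L^p$-spaces is stable under $\ell^p$-sums and under
ultraproducts \cite{Hei}. The map $x\mapsto\delta_x\in\ell^p(K)$ is equivariant, so the exponent $\alpha=0$
is always attained. Gaussian variables turn an affine isometric action on a Hilbert space into one on an
$L^p$-space with the same orbit metric, so that $R^p_\bullet(K)\ge R^2_\bullet(K)$ for every $p\ge1$ (see
\cite[Lemma 2.3]{NP08}).

The letters $c,C$ denote positive constants which may change from line to line. They may depend on $p$, on
the groups and on the given embeddings, but on nothing else.

%---------------------------------------------------------------------------
\section{Random subsets of the base group}\label{Rand}

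\begin{Prop}\label{Hash}
Let $1\le p\le2$ and let $\varphi$ be a Lipschitz map from $G$ to an $L^p$-space. For every integer $k\ge1$
and every real $\sigma\ge1$, there are a probability space $(\Omega,\PP)$, a random subset
$Y=Y_\omega\subset G$ and a random function $w=w_\omega:G\to[0,1]$ vanishing on $Y$, with the following
properties.
\begin{enumerate}
\item[(a)] If $d(x,y)=1$, then $\E|w(x)-w(y)|^p\le C\,16^{-k}k^3\sigma^{-p}(1+\log\sigma)$.
\item[(b)] If $1\le N\le 2^k$ and $\varphi(z_0),\dots,\varphi(z_N)$ are $\sigma$-separated, then
\[
\PP\big(w(z_0)=1\text{ and }Y\cap\{z_1,\dots,z_N\}\ne\varnothing\big)\ge\tfrac12\,N\,16^{-k}\ .
\]
\item[(c)] If $\varphi$ is equivariant, then $G$ acts on $\Omega$, preserving $\PP$, in such a way that
$Y_{g\omega}=gY_\omega$ and $w_{g\omega}(gx)=w_\omega(x)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Since $p\le2$, the function $v\mapsto\exp(-\|v\|^p)$ is positive definite on $L^p$ \cite{BDK}. By the
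theorems of Bochner and Kolmogorov, there are real random variables $(Z_x)_{x\in G}$ such that
\[
\E\exp\Big(i\sum a_xZ_x\Big)=\exp\Big(-\Big\|\sum a_x\varphi(x)\Big\|^p\Big)
\]
for all finitely supported real families $(a_x)$. In particular, $Z_x-Z_y$ has the law of
$\|\varphi(x)-\varphi(y)\|\,Z$, where $\E e^{itZ}=e^{-|t|^p}$. The classical tail estimate
$\PP(|Z|>s)\le Cs^{-p}$ gives
\begin{equation}\label{Tail}
\E\min\{\sigma,|Z|\}^p\le C(1+\log\sigma)\ .
\end{equation}

Let $\T=\R/\Z$, and write $|u|$ for the distance from $u\in\T$ to $0$. Take $V$ uniform on $\T$ and
independent of $(Z_x)$, and put
\[
U_x=V+Z_x/\sigma\in\T\ .
\]
Each $U_x$ is uniform, and independent of $U_y-U_x$. If $\|\varphi(x)-\varphi(y)\|\ge\sigma$, the $n$-th
Fourier coefficient of the law of $U_y-U_x$ lies between $0$ and $e^{-2\pi|n|}$. This law then has a density
bounded by $\sum_{n\in\Z}e^{-2\pi|n|}<2$. Hence
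\begin{equation}\label{Dens}
\|\varphi(x)-\varphi(y)\|\ge\sigma\ \Longrightarrow\ (U_x,U_y)\text{ has a density at most $2$ on }\T^2\ .
\end{equation}

Let $\PP$ be the law on $\Omega=(\T^G)^k$ of $k$ independent copies $U^1,\dots,U^k$ of $U$. We set
\[
m(x)=\max_{1\le l\le k}|U^l_x|\ ,\qquad Y=\Big\{x:m(x)\le\frac1{32}\Big\}\ ,\qquad
w(x)=\min\Big\{1,\,32k\Big(m(x)-\frac1{32}\Big)^{+}\Big\}\ .
\]
Thus $w$ vanishes on $Y$, and $w(x)<1$ exactly when $m(x)<(1+1/k)/32$. Consequently
\[
\PP(x\in Y)=16^{-k}\ ,\qquad\PP(w(x)<1)=(1+1/k)^k\,16^{-k}\le3\cdot16^{-k}\ .
\]

(a) Let $d(x,y)=1$. As $w(x)=w(y)$ unless one of these two numbers is less than $1$, we have
\[
|w(x)-w(y)|^p\le\big(\mathbf 1_{w(x)<1}+\mathbf 1_{w(y)<1}\big)
\sum_{l=1}^k\min\big\{1,32k\,|U^l_x-U^l_y|\big\}^p\ .
\]
Each of the two indicators is independent of the sum. Let $\kappa\ge1$ be a Lipschitz constant for $\varphi$.
The expectation of each term of the sum is at most
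\[
\E\min\{1,32k\kappa|Z|/\sigma\}^p\le(32k\kappa/\sigma)^p\;\E\min\{\sigma,|Z|\}^p\ .
\]
Now (a) follows from (\ref{Tail}) and $k^{p+1}\le k^3$.

(b) If $w(z_j)<1$, all the $U^l_{z_j}$ lie in the arc of length $1/8$ centred at $0$. So (\ref{Dens}) gives,
for $i\ne j$,
\[
\PP\big(z_i\in Y,\ w(z_j)<1\big)\le\Big(2\cdot\frac1{16}\cdot\frac18\Big)^k=16^{-k}\,4^{-k}\ .
\]
For $1\le i\le N$, consider the event that $z_i\in Y$ and $w(z_j)=1$ for all
$j\in\{0,\dots,N\}\setminus\{i\}$. Its probability is at least $16^{-k}(1-N4^{-k})\ge16^{-k}/2$. These $N$
events are disjoint, and they are contained in the event of (b).

(c) Let $G$ act on $\T^G$ by $(gu)_x=u_{g^{-1}x}$, and diagonally on $\Omega$. Only the invariance of the law
of $U$ needs a proof. Its Fourier coefficient at a finitely supported family of integers $(n_x)$ vanishes if
$\sum n_x\ne0$, and otherwise equals
\[
\exp\Big(-(2\pi/\sigma)^p\,\Big\|\sum n_x\varphi(x)\Big\|^p\Big)\ .
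\]
When $\sum n_x=0$, the vector $\sum n_x\varphi(gx)$ is the image of $\sum n_x\varphi(x)$ under the linear
part of $g$, so it has the same norm. The Fourier coefficients are therefore $G$-invariant.
\end{proof}

%---------------------------------------------------------------------------
\section{Compression: lower bounds}\label{Low}

In this section $1\le p\le2$. We fix $\alpha,\beta\in[0,1]$ and Lipschitz maps $f$ and $\varphi$, from $H$
and $G$ to $L^p$-spaces, such that
\begin{equation}\label{Data}
\|f(h)-f(h')\|\ge d(h,h')^\alpha\ ,\qquad\|\varphi(x)-\varphi(y)\|\ge d(x,y)^\beta
\end{equation}
for all pairs of distinct points. After a translation, we may assume that $f(1_H)=0$. The key step is to
construct a map which detects the sets given by Lemma \ref{Tour}.

\begin{Prop}\label{Key}
There is a Lipschitz map $\Psi$ from $\Gamma$ to an $L^p$-space, equivariant if $\varphi$ is, with the
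following property. Let $\gamma=(\lambda,x)$ and $\gamma'=(\mu,y)$, let $N,r\ge1$, and let
$z_1,\dots,z_N\in A$ be such that $x,z_1,\dots,z_N$ are $r$-separated. Then
\[
\|\Psi(\gamma)-\Psi(\gamma')\|^p\ge\frac{c\,N\,r^{\beta p}}{(1+\log D)^8}\ .
\]
\end{Prop}

\begin{proof}
For $\lambda\in\Lambda$ and $Y\subset G$, let $\lambda^Y\in\Lambda$ be equal to $\lambda$ on $Y$ and to $1_H$
elsewhere. Given integers $j,k\ge1$, apply Proposition \ref{Hash} with $k$ and $\sigma_j=2^{j-1}$, and define
\[
\Phi_{j,k}:\Gamma\to L^p(\Omega;\ell^p(\Lambda))=L^p(\Omega\times\Lambda)\ ,\qquad
\Phi_{j,k}(\lambda,x)(\omega)=w_\omega(x)\,\delta_{\lambda^{Y_\omega}}\ .
\]
There is no measurability issue, as $\lambda^{Y_\omega}$ only depends on the intersection of $Y_\omega$ with
the finite support of $\lambda$.

Changing $\lambda_x$ does not change $\Phi_{j,k}(\lambda,x)$. Indeed, either $x\in Y$ and then $w(x)=0$, or
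$x\notin Y$ and then $\lambda^Y$ is unaffected. For $t\in T$, property (a) gives
\[
\|\Phi_{j,k}(\lambda,x)-\Phi_{j,k}(\lambda,xt)\|^p=\E|w(x)-w(xt)|^p\le C\,16^{-k}k^3j\,\sigma_j^{-p}\ .
\]
We put
\[
\Psi(\gamma)=\Big(a_{j,k}\big(\Phi_{j,k}(\gamma)-\Phi_{j,k}(1_\Gamma)\big)\Big)_{j,k\ge1}\ ,
\qquad\text{where}\quad a_{j,k}^p=\frac{16^k\sigma_j^p}{k^5j^3}\ .
\]
Since $\sum_{j,k}j^{-2}k^{-2}<\infty$, the increments of $\Psi$ along the edges of the Cayley graph of
$\Gamma$ are bounded in the $\ell^p$-sum of the target spaces. So $\Psi$ takes its values in this sum, and it
is Lipschitz.

We turn to the lower bound. If $Y$ meets $A$, then $\lambda^Y\ne\mu^Y$, and the vectors
$\delta_{\lambda^Y}$ and $\delta_{\mu^Y}$ have disjoint supports. Therefore
\[
\|\Phi_{j,k}(\gamma)-\Phi_{j,k}(\gamma')\|^p\ge\PP\big(w(x)=1\text{ and }Y\cap A\ne\varnothing\big)\ .
\]
Choose $j$ with $\sigma_j\le r^\beta<2\sigma_j$, and the least $k\ge1$ with $N\le2^k$. As $N\le D$ and
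$r\le D$, both $j$ and $k$ are at most $1+\log_2D$. By (\ref{Data}), property (b) applies with $z_0=x$, and
it gives
\[
\|\Psi(\gamma)-\Psi(\gamma')\|^p\ge\frac{N\sigma_j^p}{2k^5j^3}\ge\frac{c\,N\,r^{\beta p}}{(1+\log D)^8}\ .
\]

Suppose finally that $\varphi$ is equivariant. For $\eta\in\Lambda$, $g\in G$ and
$(\omega,\xi)\in\Omega\times\Lambda$, set
\[
\eta\cdot(\omega,\xi)=(\omega,\eta^{Y_\omega}\xi)\ ,\qquad g\cdot(\omega,\xi)=(g\omega,g\cdot\xi)\ .
\]
The map $\eta\mapsto\eta^Y$ is an endomorphism of $\Lambda$, and $g\cdot\eta^Y=(g\cdot\eta)^{gY}$. So, by
property (c), these formulas define a measure-preserving action of $\Gamma$ on $\Omega\times\Lambda$. The
element $(\eta,g)$ sends $(\omega,\lambda^{Y_\omega})$ to $(g\omega,(\eta\,(g\cdot\lambda))^{Y_{g\omega}})$,
and $w_\omega(x)=w_{g\omega}(gx)$. This says that $\Phi_{j,k}$ is equivariant for the associated isometric
representation $\pi_{j,k}$. Hence $\Psi$ is equivariant for the affine action
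$\gamma\cdot v=\pi(\gamma)v+\Psi(\gamma)$, where $\pi=\bigoplus\pi_{j,k}$.
\end{proof}

\begin{Prop}\label{Emb}
There is a Lipschitz map $F$ from $\Gamma$ to an $L^p$-space, equivariant if $f$ and $\varphi$ are, such that
\[
\|F(\gamma)-F(\gamma')\|\ge\frac{c\,D^\tau}{(1+\log D)^9}\qquad\text{for all }\gamma\ne\gamma'\ ,
\]
where $\tau=\min\{\alpha,\beta,1/p\}$. If $G$ is virtually cyclic and $\beta=1$, one may take
$\tau=\theta_p(\alpha)$; if moreover $H$ is bounded, one may take $\tau=1$.
\end{Prop}

\begin{proof}
Define, with values in the $\ell^p$-sum of the target spaces,
\[
F(\lambda,x)=\Big(\varphi(x),\ \big(f(\lambda_z)\big)_{z\in G},\ \Psi(\lambda,x)\Big)\ .
\]
This map is Lipschitz, as one checks on the edges of the Cayley graph. In the equivariant case, $\Gamma$ acts
on the first component through $G$, on the second one by $((\eta,g)\cdot v)_z=\eta_z\cdot v_{g^{-1}z}$ as in
\cite{SV}, and on the third one as above. Then $F$ is equivariant.

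Let $\gamma\ne\gamma'$ and $\Delta=\|F(\gamma)-F(\gamma')\|$. By (\ref{Data}), we have $\Delta\ge1$ and
\begin{equation}\label{Three}
\Delta\ge d(x,y)^\beta\ ,\qquad\Delta^p\ge\sum_{z\in A}d(\lambda_z,\mu_z)^{\alpha p}\ ,\qquad
\Delta\ge\|\Psi(\gamma)-\Psi(\gamma')\|\ .
\end{equation}
Put $\tau=\min\{\alpha,\beta,1/p\}$; we may assume that $\tau>0$. By (\ref{Dist}) and Lemma \ref{Tour}, at
least one of the following cases occurs.
\begin{description}
\item[Case $d(x,y)\ge D/3$:] Then $\Delta\ge(D/3)^\tau$.
\item[Case $J\ge D/3$:] As $\tau p\le1$, we have
$\Delta^p\ge\sum_{z\in A}d(\lambda_z,\mu_z)^{\tau p}\ge J^{\tau p}\ge(D/3)^{\tau p}$.
\item[Case $A\not\subset\{x\}$ and $2Nr(1+\log D)\ge D/3$:] As $Nr^{\beta p}\ge(Nr)^{\tau p}$, Proposition
\ref{Key} gives $\Delta^p\ge c\,D^{\tau p}(1+\log D)^{-9}$.
\end{description}
This proves the first assertion.

Suppose now that $G$ is virtually cyclic and $\beta=1$. Let $r\ge1$ be the least integer such that $A$ lies
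in the closed ball $B$ of centre $x$ and radius $r$, and put $u=\Delta\,(1+\log D)^8\ge1$. We have
$r\le Cu$: this is clear if $r=1$, and otherwise it is Proposition \ref{Key} with $N=1$. Since $G$ has linear
growth, $|A|\le|B|\le Cu$. Going around a spanning tree of $B$, we get
\[
L\le d(x,y)+2|B|\le Cu\ .
\]
If $H$ is bounded, then $J\le C|A|$, so that $D\le Cu$ as required. If $\alpha\le1/p$, the value
$\tau=\theta_p(\alpha)$ is given by the first assertion. If $\alpha>1/p$, H\"older's inequality and
(\ref{Three}) give
\[
J\le|A|^{1-\frac1{\alpha p}}\,\Delta^{\frac1\alpha}\le C\,u^{1-\frac1{\alpha p}+\frac1\alpha}
=C\,u^{1/\theta_p(\alpha)}\ .
\]
As $\theta_p(\alpha)\le1$, we obtain $D\le Cu^{1/\theta_p(\alpha)}$, which ends the proof.
\end{proof}

\begin{Rem}
The logarithmic factor in Proposition \ref{Emb} cannot be removed in general. For $p=1$, $H=\Z/2\Z$ and
$G=\Z^2$, we may take $\alpha=\beta=1$, while $\Gamma$ has no bi-Lipschitz embedding into $L^1$ \cite{ACC}.
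\end{Rem}

%---------------------------------------------------------------------------
\section{Compression: upper bounds and Theorem \ref{Lp}}\label{Up}

In this section $p\ge1$ is arbitrary, and $q=\min\{p,2\}$. As in \cite{AGS,BZ}, we test embeddings on cubes
of lamp configurations. We use a version of Enflo's cube inequality in which the function may vary with the
direction. Below, $\eps$ is uniform in $\{\pm1\}^n$, and $\eps^{(i)}$ is obtained from $\eps$ by changing the
$i$-th sign.

\begin{Lem}\label{Cube}
Let $F_1,\dots,F_n$ be maps from $\{\pm1\}^n$ to an $L^p$-space, such that
$\|F_{i+1}(\eps)-F_i(\eps)\|\le M$ for all $i<n$ and all $\eps$. Then
\[
\big(\E\|F_n(\eps)-F_n(-\eps)\|^p\big)^{1/p}\le2nM+C\,n^{1/q}
\Big(\frac1n\sum_{i=1}^n\E\|F_i(\eps)-F_i(\eps^{(i)})\|^p\Big)^{1/p}\ ,
\]
where $C$ only depends on $p$.
\end{Lem}

\begin{proof}
Let $\E_i$ be the conditional expectation given $\eps_1,\dots,\eps_i$. Put
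\[
X_i=\E_iF_i-\E_{i-1}F_i=\tfrac12\,\E_i\big(F_i(\eps)-F_i(\eps^{(i)})\big)\ .
\]
The $X_i$ are martingale differences, and
\[
F_n-\E F_1=\sum_{i=1}^nX_i+\sum_{i=1}^{n-1}\E_i(F_{i+1}-F_i)\ .
\]
The last sum has norm at most $nM$. For real martingale differences, one has
\[
\E\Big|\sum X_i\Big|^p\le C\,n^{p/q-1}\sum\E|X_i|^p\ .
\]
This is trivial for $p=1$. For $p>1$, it follows from Burkholder's inequality
$\E|\sum X_i|^p\le C\,\E(\sum X_i^2)^{p/2}$ \cite{Bur} and from
$(\sum X_i^2)^{p/2}\le n^{p/q-1}\sum|X_i|^p$. By integration, the same estimate holds for $L^p$-valued
differences. Next, Jensen's inequality gives $\E\|X_i\|^p\le\E\|F_i(\eps)-F_i(\eps^{(i)})\|^p$. We conclude
by comparing both $F_n(\eps)$ and $F_n(-\eps)$ with $\E F_1$.
\end{proof}

\begin{Prop}\label{UpG}
If $G$ is not virtually cyclic, then $R^p_\bullet(\Gamma)\le1/q$.
\end{Prop}

\begin{proof}
It is enough to consider $R^p(\Gamma)$. Fix $s\in S\setminus\{1_H\}$. By (\ref{Dist}), the elements of
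$\Gamma$ whose lamps take their values in $\{1_H,s\}$ form an isometric copy of $(\Z/2\Z)\wr G$.

If $G$ has polynomial growth, it is virtually nilpotent \cite{Gro}; not being virtually cyclic, it has at
least quadratic growth. For such a group, Naor and Peres proved that $R^p((\Z/2\Z)\wr G)=1/q$ \cite{NP11}.

Suppose that $G$ does not have polynomial growth. Let $F$ be $1$-Lipschitz on $\Gamma$, with
$\|F(\gamma)-F(\gamma')\|\ge c\,D^\alpha$. Let $z_1,\dots,z_n$ be the points of the ball of radius $r$ around
$1_G$, and let $\lambda^\eps$ be equal to $s$ at the $z_i$ with $\eps_i=1$ and to $1_H$ elsewhere. Lemma
\ref{Cube}, with all the $F_i(\eps)$ equal to $F(\lambda^\eps,1_G)$ and $M=0$, gives
$c\,n^\alpha\le Cn^{1/q}(2r+1)$. If $\alpha>1/q$, this bounds $n$ by a polynomial in $r$, which is a
contradiction.
\end{proof}

\begin{Prop}\label{UpH}
If $H$ is unbounded, then $R^p_\bullet(\Gamma)\le\theta_q(R^p_\bullet(H))$.
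\end{Prop}

\begin{proof}
Put $a=R^p_\bullet(H)$. As $\min\{a,1/q\}\le\theta_q(a)$, inequality (\ref{Triv}) allows us to assume that
$R^p_\bullet(\Gamma)>1/q$, and then $a>1/q$. Take $\alpha$ with $1/q<\alpha<R^p_\bullet(\Gamma)$, and set
\[
\zeta=\frac{\alpha\,(1-1/q)}{1-\alpha}\ .
\]
The inequality $\alpha\le\theta_q(a)$ is equivalent to $\zeta\le a$, which we are going to prove. Let $F$ be
a $1$-Lipschitz map from $\Gamma$ to an $L^p$-space $E$, equivariant in the equivariant case, with
$\|F(\gamma)-F(\gamma')\|\ge c_0D^\alpha$.

Given $r\ge1$, let $n$ be the integer part of $(c_0r^\alpha/4)^{1/(1-\alpha)}$. We assume that $r\ge r_0$,
where $r_0\ge2$ is large enough to ensure that $n\ge1$. As $G$ is infinite, its Cayley graph contains a path
with $n$ distinct consecutive vertices $x_1,\dots,x_n$. Take any pairs $(h_i^+,h_i^-)$ of elements of $H$
with $d(h_i^+,h_i^-)\ge r$, for $1\le i\le n$. Let $\lambda^\eps$ be equal to $h_i^{\eps_i}$ at $x_i$ and to
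$1_H$ elsewhere, and put $F_i(\eps)=F(\lambda^\eps,x_i)$. Lemma \ref{Cube} applies with $M=1$. Its left-hand
side is at least $c_0(nr)^\alpha$, while $2n\le c_0(nr)^\alpha/2$ by the choice of $n$. Hence
\begin{equation}\label{Edge}
\Big(\frac1n\sum_{i=1}^n\E\|F_i(\eps)-F_i(\eps^{(i)})\|^p\Big)^{1/p}\ge c\,n^{\alpha-1/q}\,r^\alpha
\ge c_1r^\zeta\ ,
\end{equation}
where $c_1>0$ depends neither on $r$ nor on the pairs.

\smallskip
\emph{The equivariant case.} Let $h\in H$ have length $r\ge r_0$, and take all the pairs equal to $(1_H,h)$.
Then $(\lambda^{\eps^{(i)}},x_i)=(\lambda^\eps,x_i)\,h^{\pm1}$, so every norm in (\ref{Edge}) equals
$\|F(h)-F(1)\|$. Thus $\|F(h)-F(1)\|\ge c_1r^\zeta$. For the shorter elements $h\ne1_H$, we have
$\|F(h)-F(1)\|\ge c_0$. As $H$ is unbounded and $F$ is Lipschitz, this forces $\zeta\le1$, and the
restriction of $F$ to $H$ shows that $\zeta\le a$.

\smallskip
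\emph{The non-equivariant case.} We use the duality between embeddings and averaged inequalities, in the
spirit of \cite{LLR}. Fix $r\ge r_0$, a finite non-empty set $P$ of pairs $(h,h')$ with $d(h,h')\ge r$, and a
probability measure $\nu$ on $P$. Choose the pairs $(h_i^+,h_i^-)$ independently according to $\nu$. Choose
also $\eps$ and $i\in\{1,\dots,n\}$ uniformly, all the choices being independent. Call $\Omega'$ the
resulting finite probability space. For $h\in H$, let $\lambda^{\eps,i,h}$ be obtained from $\lambda^\eps$ by
giving it the value $h$ at $x_i$. The formula
\[
f_\nu(h)=F(\lambda^{\eps,i,h},x_i)
\]
defines a $1$-Lipschitz map $f_\nu:H\to L^p(\Omega';E)$. Given $i$, the values of $\lambda^\eps$ outside
$x_i$ are independent of $(h_i^+,h_i^-)$, which has law $\nu$. So the average of the $p$-th power of the
left-hand side of (\ref{Edge}), over the choice of the pairs, is
\begin{equation}\label{Aver}
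\sum_{(h,h')\in P}\nu(h,h')\,\|f_\nu(h)-f_\nu(h')\|^p\ge(c_1r^\zeta)^p\ .
\end{equation}

Let $\mathcal C\subset\R^P$ be the set of vectors $(\|f(h)-f(h')\|^p)_{(h,h')\in P}$, where $f$ runs over the
$1$-Lipschitz maps from $H$ to $L^p$-spaces. Weighted direct sums show that $\mathcal C$ is convex. Let
$\mathcal O$ be the open convex set of the vectors all of whose coordinates exceed $(c_1r^\zeta/2)^p$. If
$\mathcal C$ and $\mathcal O$ were disjoint, there would be a non-zero linear form $\nu$ with
$\sup_{\mathcal C}\nu\le\inf_{\mathcal O}\nu$. Its coefficients would be non-negative, and we could normalize
it to be a probability measure. Then $\inf_{\mathcal O}\nu=(c_1r^\zeta/2)^p$, contradicting (\ref{Aver}).

So there is a $1$-Lipschitz map, which we may take to vanish at $1_H$, sending the two points of each pair of
$P$ at distance at least $c_1r^\zeta/2$. An ultraproduct over the directed set of all $P$ yields a
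$1$-Lipschitz map $f_r$ from $H$ to an $L^p$-space, with $f_r(1_H)=0$ and
\[
d(h,h')\ge r\ \Longrightarrow\ \|f_r(h)-f_r(h')\|\ge c_1r^\zeta/2\ .
\]
Finally, let $f$ be the $\ell^p$-sum of $h\mapsto\delta_h$ and of the maps $j^{-2}f_{2^j}$ for $2^j\ge r_0$.
It is Lipschitz, and $\|f(h)-f(h')\|\ge c\,d(h,h')^\zeta(1+\log d(h,h'))^{-2}$ for $h\ne h'$. As $H$ is
unbounded, we get $\zeta\le1$, and then $\zeta\le a$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Hilb} and \ref{Lp}]
Here $q=p$. The upper bounds are given by (\ref{Triv}) and Propositions \ref{UpG} and \ref{UpH}.

For the lower bounds, let $\alpha<R^p_\bullet(H)$ or $\alpha=0$, and let $\beta<R^p_\bullet(G)$ or $\beta=0$.
After rescaling, there are maps $f$ and $\varphi$ as in (\ref{Data}), equivariant in the equivariant case. If
$G$ is virtually cyclic, it acts properly and cocompactly on $\R$ by isometries. The direct sum of an orbit
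map and of $x\mapsto\delta_x$ is then equivariant and bi-Lipschitz, so that we may take $\beta=1$. In each
case, Proposition \ref{Emb} gives $R^p_\bullet(\Gamma)\ge\tau$. It remains to let $\alpha$ tend to
$R^p_\bullet(H)$ and, if $G$ is not virtually cyclic, $\beta$ to $R^p_\bullet(G)$.
\end{proof}

%---------------------------------------------------------------------------
\section{Compression for $p>2$: Theorem \ref{Big}}\label{Large}

We need the sharp metric $X_p$ inequality of Naor \cite{Naor}. We write $\Z_{8m}=\Z/8m\Z$, we let
$e_1,\dots,e_n$ be the standard generators of $\Z_{8m}^n$, and we put $\eps_I=\sum_{j\in I}\eps_je_j$.

\begin{Thm}[Naor]\label{Xp}
Let $p\ge2$, and let $k,m,n$ be positive integers with $k\le n$ and $m\ge\sqrt{n/k}$. Every map $f$ from
$\Z_{8m}^n$ to an $L^p$-space satisfies
\begin{multline*}
\E\|f(u+4m\eps_I)-f(u)\|^p\\
\le C\,m^p\Big(\frac kn\sum_{j=1}^n\E\|f(u+e_j)-f(u)\|^p+\Big(\frac kn\Big)^{p/2}\E\|f(u+\eps)-f(u)\|^p\Big)\ .
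\end{multline*}
Here $u\in\Z_{8m}^n$, $\eps\in\{\pm1\}^n$ and the $k$-element subset $I\subset\{1,\dots,n\}$ are uniform and
independent, and $C$ only depends on $p$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{Big}]
(1) The inequality was recalled in Section \ref{Prel}. By (\ref{Triv}) and Propositions \ref{UpG} and
\ref{UpH}, with $q=2$, the number $R^p_\bullet(\Gamma)$ is at most the value of the formula of Theorem
\ref{Hilb} at $R^p_\bullet(H)$ and $R^p_\bullet(G)$. This gives the case of equality.

(2) The word length of $v\in H=\ell^p$ is $\lceil\|v\|\rceil$. So $v\mapsto(v,\delta_v)$ is equivariant and
bi-Lipschitz, and $R^p_\bullet(H)=1$. Since $R^2_\bullet(F_2)\ge1/2$ \cite{GK}, Theorem \ref{Hilb} and
Proposition \ref{UpG} give $R^p_\bullet(\Z\wr F_2)=1/2$.

Let $F$ be a $1$-Lipschitz map from $H\wr F_2$ to an $L^p$-space, with
$\|F(\gamma)-F(\gamma')\|\ge c\,D^\alpha$. Put $s=1-2/p$ and, for an integer $m\ge2$,
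\[
r=m^s\ ,\qquad N=\lceil m^{2/s}\rceil\ ,\qquad n=Nm^2\ .
\]
For $u\in\Z_{8m}^{m^2}$, let $v(u)\in\ell^p$ have as its first $2m^2$ coordinates the numbers
$r\cos(\pi u_j/4m)$ and $r\sin(\pi u_j/4m)$, the other ones being $0$. If all the coordinates of $u-u'$ lie in
$\{0,\pm1\}$, then
\[
\|v(u)-v(u')\|\le m^{2/p}\cdot\frac{\pi r}{4m}<1\ .
\]
If some coordinate of $u-u'$ equals $4m$, then $\|v(u)-v(u')\|\ge r$.

Choose distinct points $z_1,\dots,z_N\in F_2$ of length at most $C\log N$. Cut $u\in\Z_{8m}^n$ into $N$
blocks $u^1,\dots,u^N\in\Z_{8m}^{m^2}$. Let $\lambda^u$ be equal to $v(u^i)$ at $z_i$ and to $0$ elsewhere,
and put $f(u)=F(\lambda^u,1)$. We estimate the three terms of Theorem \ref{Xp}, with $k=N$.

Changing the coordinates of a single block by at most $1$ moves $f$ by at most $C\log N$. In particular,
$\|f(u+e_j)-f(u)\|\le C\log N$.

Next, fix $u$ and $\eps$. For $\eta\in\{\pm1\}^N$, let $u(\eta)$ have $i$-th block $u^i$ if $\eta_i=1$, and
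$u^i+\eps^i$ otherwise. Lemma \ref{Cube}, with $M=0$, bounds the average over $\eta$ of
$\|f(u(\eta))-f(u(-\eta))\|^p$ by $(C\sqrt N\log N)^p$. When $\eta$ is fixed and $u,\eps$ are random, the pair
$(u(\eta),u(-\eta))$ has the same law as $(u,u+\eps)$. Therefore
\[
\E\|f(u+\eps)-f(u)\|^p\le(C\sqrt N\log N)^p\ .
\]

Finally, $I$ misses a given block with probability at most $(1-1/N)^N\le1/e$. So the expected number of
blocks met by $I$ is at least $(1-1/e)N$, and this number is at least $N/2$ with probability at least $1/4$.
In that case $\|f(u+4m\eps_I)-f(u)\|\ge c\,(Nr/2)^\alpha$.

Since $m\le N^{s/2}=N^{1/2-1/p}$, Theorem \ref{Xp} now gives
\[
(Nr)^\alpha\le C\,\big(mN^{1/p}+\sqrt N\big)\log N\le C\sqrt N\log N\ .
\]
As $r\ge c\,N^{s^2/2}$, letting $m$ tend to infinity yields $\alpha\le1/(2+s^2)$.
\end{proof}

%---------------------------------------------------------------------------
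\section{Compression: examples}\label{Examples}

Theorem \ref{Hilb} gives $R(H\wr G)=1/2$ as soon as $R(H),R(G)\ge1/2$ and $G$ is not virtually cyclic. This
applies to $(\Z/2\Z)\wr((\Z/2\Z)\wr\Z)$, a group singled out in \cite{NP11}. It also applies to the wreath
product of Thompson's group $F$ with itself, since $R(F)=1/2$ \cite{AGS}. We end with the two families of the
introduction.

\begin{proof}[Proof of Corollary \ref{Ex}]
Put $q=\min\{p,2\}$. It suffices to prove that $R^p(K)\le1/q$ for all $p$, and that $R^p_K(K)\ge1/p$ for
$p\le2$. Indeed, the lower bound for $p>2$ follows from the one for $p=2$.

For $p\le2$, Theorem \ref{Lp} gives $R^p_\bullet(W_2)=p/(2p-1)\ge1/p$. By induction, it then gives
$R^p_\bullet(W_k)=1/p$ for $k\ge3$. The upper bound for $p>2$ is Proposition \ref{UpG}.

The Magnus embedding $S_{r,d+1}\to\Z^r\wr S_{r,d}$ is a bi-Lipschitz homomorphism \cite{Sale}. Starting from
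$S_{r,1}=\Z^r$, Theorem \ref{Lp} and an induction on $d$ give $R^p_\bullet(S_{r,d})\ge1/p$ for $p\le2$.

For the upper bound, we use the following result of Austin, Naor and Peres \cite{ANP}, in the form stated in
the introduction of \cite{NP11}. If $K$ is amenable and its simple random walk satisfies
$\E\,d(1,g_t)\ge c\,t^{b}$ for all $t$, then $R^p(K)\le1/(qb)$. So it is enough to check this hypothesis for
$K=S_{r,d}$ and every $b<1$.

A word in the generators traces a path in $\Z^r$. For $d\ge2$, the algebraic number of times this path
crosses a given edge only depends on the element of $S_{r,d}$ which the word represents \cite{Sale}. Hence
$d(1,g_t)$ is at least the number of edges crossed exactly once by the projected walk $X_0,\dots,X_t$ in
$\Z^r$. For $1\le i\le t-2$, the edge $\{X_i,X_{i+1}\}$ is such an edge if the following two conditions hold:
\begin{itemize}
\item $X_{i-1}\ne X_{i+1}$, and $X_j\ne X_i$ for all $j<i$;
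\item $X_{i+2}\ne X_i$, and $X_j\ne X_{i+1}$ for all $j$ with $i+1<j\le t$.
\end{itemize}
Given the step $X_{i+1}-X_i$, these conditions are independent. By symmetry, each of them has probability at
least $1-1/(2r)$ times the probability that the walk does not return to its origin within $t$ steps. As
$r\ge2$, the latter is at least $c/\log t$ \cite{DE}. Thus $\E\,d(1,g_t)\ge c\,t/(\log t)^2$ for $t\ge3$,
which is what we needed.
\end{proof}

\end{document}
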